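\documentclass[12pt]{article}
\usepackage{amsfonts}
\title{Outer Billiards, Polygon Exchanges, and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}

\def\F{\mbox{\boldmath{$F$}}}
\def\Q{\mbox{\boldmath{$Q$}}}
\def\R{\mbox{\boldmath{$R$}}}
\def\Z{\mbox{\boldmath{$Z$}}}

\begin{document}
\maketitle

\section{Introduction}

Outer billiards dates from a 1959 lecture of B. H. Neumann [{\bf N\/}], and
it became widely known when J. Moser [{\bf M\/}] used it to illustrate the
stability problem for the solar system. In this paper the table is a convex
polygon $P$. Given $z \in \R^2-P$, we look for the vertex $v$ such that the
ray from $z$ through $v$ touches $P$ only at $v$ and has $P$ on its right.
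We then set
$$T(z)=2v-z.$$
This is {\it the outer billiards map\/}. It is injective and area preserving,
and it is defined away from finitely many rays.

The basic problem is to say what the orbits of $T$ can look like.
When $P$ has rational vertices they are all periodic
[{\bf VS\/}], [{\bf Ko\/}], [{\bf GS\/}].
Tabachnikov [{\bf Ta\/}] found a self-similar set of aperiodic points for the
regular pentagon, and Schwartz [{\bf S2\/}] analyzed the regular octagon.
See also [{\bf BC\/}].
Belyi, Kanel-Belov, Rukhovich and Timorin [{\bf BKRT\/}] used scissors
congruence invariants to produce aperiodic points for every regular $n$-gon
with $n \not = 3,4,6$.
Trapezoids have only bounded orbits [{\bf G\/}], whereas irrational kites have
unbounded ones [{\bf S1\/}]. For the Penrose kite, the aperiodic orbits fill a
set of Hausdorff dimension $1$ [{\bf S3\/}]. There is a survey in
[{\bf S5\/}].

In much of this work, the decisive step is to pass to a first return map and
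to recognize it as a {\it polygon exchange\/}. This is a map which cuts a
region into finitely many polygons and reassembles them by translations and
point reflections. For the octagon one gets an exchange with a renormalization
scheme, and the scheme accounts for the fractals found in [{\bf S2\/}].
The pictures of the heptagon in the same paper suggest that far more
complicated things can happen. So, one wants to know which polygon exchanges
come from outer billiards.

At first sight they ought to be quite special. Along each of its rays of
discontinuity, $T$ slides one side past the other, parallel to the ray and
always in the same sense. Moreover, a convex polygon has at most two sides in
any one direction. A general exchange has arbitrary jumps, along as many
parallel lines as one likes.

The purpose of this paper is to show that there is nevertheless no restriction
at all. {\it Every polygon exchange is a first return map of outer billiards
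on a convex polygon.\/} The realization has the following three properties.

\begin{itemize}
\item It is exact. After rescaling, the return map to a two dimensional region
is equal to the given exchange.
\item It occurs near every table. The polygon can be taken as close as we like
to any given convex body, for instance to the regular octagon.
\item It respects arithmetic. If the exchange is defined over a real field,
then so is the polygon.
\end{itemize}

The precise statement is Theorem \ref{main}. It turns every example from the
theory of polygon exchanges into an example in outer billiards. For instance,
arbitrarily close to any convex body there are polygons with an orbit that is
dense in an open set, and polygons with a square on which the return map is
weakly mixing. We know of no earlier example of either kind in the literature.
Likewise, every interval exchange is the return map to a segment.

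Schwartz [{\bf S4\/}] goes in the opposite direction, and attaches a higher
dimensional polytope exchange to a polygonal outer billiards system.
Ashwin, Goetz, Peres and Rodrigues [{\bf AGPR\/}] study embeddings of interval
exchanges in planar piecewise isometries. Our general plan, which is to compose
many shears along one periodic orbit and then rescale, is borrowed from the
theory of universal maps in smooth dynamics. Compare Turaev [{\bf Tu\/}].
The smooth results are approximation theorems. Here we need equality, and we
need it while using each direction only once.

We should say what our theorem does not do. The polygons we construct have many
sides and satisfy exact coincidences, and the orbits we construct are bounded.
In particular, we do not settle the well known question of whether a typical
polygon has unbounded orbits.
\newline

The paper is arranged as follows.

\begin{itemize}
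\item {\bf The Main Result:\/} In \S 2 we state the theorem and derive its
consequences.
\item {\bf Slips:\/} In \S 3 we introduce the piecewise translations made by
very short sides of a table. We show that outer billiards can carry out any
sequence of them, provided that their directions are distinct.
\item {\bf Moving Polygons:\/} In \S 4 we use slips to rearrange widely
separated polygons at will.
\item {\bf Cutting and Gluing:\/} In \S 5 we write an arbitrary exchange as a
return map of a simpler one. The simpler map works like an assembly line, on
which all the cuts are made at the same time.
\item {\bf Assembly:\/} In \S 6 we put these constructions together.
\end{itemize}

\section{The Main Result}

\subsection{Polygon Exchanges}

All our polygons are compact and convex, and have nonempty interior.
A {\it region\/} is a finite union of polygons. A {\it partition\/} of a region
$X$ is a finite collection of polygons, with disjoint interiors, whose union
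is $X$.

Suppose that $X_1,\ldots,X_m$ is a partition of $X$, and that
$$f_i(y)=\pm y+w_i; \hskip 30 pt i=1,\ldots,m$$
are maps such that $f_1(X_1),\ldots,f_m(X_m)$ is another partition of $X$.
The sign may depend on $i$. The map $f$ which agrees with $f_i$ on the interior
of $X_i$ is a {\it polygon exchange\/} of $X$. We say that $f$ is
{\it defined over\/} a subfield $\F \subset \R$ if the vectors $w_i$ and the
vertices of the $X_i$ lie in $\F^2$.

\subsection{Statement of the Result}

\begin{theorem}[Main Theorem]
\label{main}
Let $f$ be a polygon exchange of a region $X$. Let $K$ be a compact convex set
with nonempty interior, and let $\epsilon>0$. For every sufficiently large $n$
there is a convex $n$-gon $P$ and a homothety $h(y)=z+\lambda y$, with
$\lambda>0$, such that the following is true.
\begin{enumerate}
\item $P$ is within Hausdorff distance $\epsilon$ of $K$, and is disjoint from
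$h(X)$.
\item For all $y \in X$ outside a finite union of segments, the forward outer
billiards orbit of $h(y)$ is defined until it returns to $h(X)$. The return
time is bounded, and the point of first return is $h(f(y))$.
\item If $f$ is defined over $\F$, then so are $P$ and $h$.
\end{enumerate}
\end{theorem}

\noindent
{\bf Remarks:\/} \newline
(i) The converse is easy. Suppose that almost every point of a region
$X \subset \R^2-P$ returns to $X$ within a fixed time. Then the return map is
injective and has the form $y \to \pm y+w$ on each of finitely many polygons,
so it is a polygon exchange. Thus the Main Theorem describes exactly, up to
homothety, the return maps of polygonal outer billiards that have bounded return
time. \newline
(ii) $X$ need not be connected, so one table can realize any finite list of
exchanges. \newline
(iii) Outside a countable union of segments, every point of $h(X)$ has a well
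defined orbit, and the orbit meets $h(X)$ in the image of an orbit of $f$.

\subsection{Some Consequences}

\begin{corollary}
Each of the following holds for a set of convex polygons which is dense, in the
Hausdorff topology, among all planar convex bodies.
\begin{enumerate}
\item The vertices lie in $\Q(2^{1/3})^2$, and there is a square in which
almost every orbit is dense. The interior of the square contains no periodic
points.
\item There is a square on which the first return map is weakly mixing with
respect to area.
\item There is a segment on which the first return map is any prescribed
interval exchange, up to scale and up to finitely many points. In particular,
it can be minimal without being uniquely ergodic.
\item There is a region on which the first return map is a finite extension of
any prescribed invertible piecewise isometry of a region, with finitely many
polygonal pieces, whose linear parts lie in a finite group.
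\end{enumerate}
\end{corollary}

\startproof
For Statement 1, let $f$ be the exchange of the unit square induced by
translation by $(2^{1/3},2^{2/3})$ on $\R^2/\Z^2$. Every orbit of this
translation is dense. A periodic point of $T$ has a whole neighborhood of
periodic points, so there cannot be one inside the square.

For Statement 2, take $f=g \times g$, where $g$ is a weakly mixing interval
exchange. Avila and Forni [{\bf AF\/}] prove that almost every interval
exchange is weakly mixing, provided that its permutation is irreducible and is
not a rotation.

For Statement 3, take $f=g \times {\rm identity}$, and choose a horizontal
segment that meets the exceptional segments in only finitely many points.
Keane [{\bf Ke\/}] gives a minimal exchange of $4$ intervals that is not
uniquely ergodic.

For Statement 4, let $g$ be the piecewise isometry, let $X$ be its domain, and
let $\Gamma$ be the finite group. Take disjoint translates of the regions
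$\gamma X$, one for each $\gamma \in \Gamma$. If $g$ has linear part $L$ at
$y$, send the point $\gamma y$ of the copy indexed by $\gamma$ to the point
$\gamma L^{-1}g(y)$ of the copy indexed by $\gamma L^{-1}$. This is a polygon
exchange, and the map $\gamma y \to y$ exhibits $g$ as a factor of it.
\endproof

The remaining sections contain the proof of the Main Theorem. We fix $K$,
$\epsilon$ and $\F$ throughout. (One may take $\F=\R$.)

\section{Slips}

\subsection{Basic Definition}

Let $u \not = 0$ and $w$ be vectors. Let $\ell$ be a line parallel to $u$, and
oriented by $u$. The associated {\it slip\/} is the map
\begin{equation}
S(y)=\left\{
\begin{array}{ll}
y+w & \mbox{if $y$ lies to the left of $\ell$,} \\
y+w+u & \mbox{if $y$ lies to the right of $\ell$.}
\end{array}\right.
\end{equation}
$S$ is not defined on $\ell$. We call $|u|$ the {\it length\/} of $S$.
The {\it direction\/} of $S$ is the class of unoriented lines parallel to
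$\ell$.

Replacing $(u,w)$ by $(-u,w+u)$ gives the same map, so we may orient $\ell$
either way. What cannot be changed is the sense of the motion. A vertical slip
raises the right half plane relative to the left one. A horizontal slip pushes
the lower half plane to the right, relative to the upper one. The inverse of a
slip is not a slip.

We write $\sigma_u$ for the slip in which $w=0$ and $\ell$ contains the origin.
Every slip has the form $\tau' \circ \sigma_u \circ \tau$, where $\tau$ and
$\tau'$ are translations.

\subsection{A Periodic Orbit with Prescribed Directions}

We first construct a table near $K$, together with a periodic orbit that runs
through a given list of directions in a given order.

\begin{lemma}
\label{orbit}
Let $\omega_1,\ldots,\omega_r$ be distinct directions, defined over $\F$.
There is an odd integer $N$, and there are oriented lines $\ell_k$ defined over
$\F$ and indexed by $k \in \Z/N$, such that the points
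$$z_k=\ell_k \cap \ell_{k+1}; \hskip 30 pt v_k=\frac{z_{k-1}+z_k}{2}$$
have the following properties.
\begin{enumerate}
\item The $z_k$ are distinct, and $\ell_k$ points from $z_{k-1}$ to $z_k$.
\item If $j \not = k$ then $v_j$ lies strictly to the right of $\ell_k$.
\item The convex hull of the $v_k$ is less than $\epsilon$ from $K$.
\item There are indices $1<k_1<\ldots<k_r<N$, no two consecutive, such that
$\ell_{k_j}$ has direction $\omega_j$.
\end{enumerate}
\end{lemma}

\startproof
By approximation, we may assume that $\partial K$ is smooth and positively
curved. Let $u(\theta)=(\cos\theta,-\sin\theta)$. Let $\ell(\theta)$ be the
tangent line that is oriented by $u(\theta)$ and has $K$ on its right, and let
$c(\theta)$ be its point of tangency. Then $c'(\theta)=R(\theta)u(\theta)$,
where $R>0$ is the radius of curvature. For $\theta'$ near $\theta$, the lines
$\ell(\theta)$ and $\ell(\theta')$ meet at
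$c(\theta)+d(\theta,\theta')u(\theta)$, where
\begin{equation}
\label{meet}
d(\theta,\theta')=
\int_{\theta}^{\theta'} R(s)\frac{\sin(\theta'-s)}{\sin(\theta'-\theta)}\,ds=
\frac{R(\theta)}{2}(\theta'-\theta)+O(|\theta'-\theta|^2).
\end{equation}

Choose $\alpha_j \in [4\pi j,4\pi j+2\pi)$ so that $\ell(\alpha_j)$ has
direction $\omega_j$. The $\alpha_j$ are distinct mod $2\pi$. So, we can fix
smooth $2\pi$-periodic functions $\beta_j$ such that $\beta_j=1$ near
$\alpha_j$ and $\beta_j=0$ near the other $\alpha_i$. Let $p=2r+2$. Our orbit
will wind $p$ times around $K$. In what follows $N$ is a large prime, and the
implied constants do not depend on $N$.

Let $s_k=2\pi p k/N$, and choose $k_j$ so that
$|s_{k_j}-\alpha_j| \leq 2\pi p/N$. Define
\begin{equation}
\Theta(s)=s+\sum_{j=1}^r(\alpha_j-s_{k_j})\beta_j(s); \hskip 20 pt
\theta_k=\Theta(s_k); \hskip 20 pt
\ell_k=\ell(\theta_k).
\end{equation}
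Then $\theta_{k+N}=\theta_k+2\pi p$. For large $N$ we have
$\theta_{k_j}=\alpha_j$, and Property 4 holds.

$\Theta$ induces a diffeomorphism of $\R/2\pi\Z$ which is $O(1/N)$ from the
identity in the $C^2$ norm. Hence
\begin{equation}
\label{diff}
0<\theta_{k+1}-\theta_k=O(1/N); \hskip 20 pt
\theta_{k+1}-2\theta_k+\theta_{k-1}=O(1/N^2).
\end{equation}
Modulo $2\pi$, the $s_k$ are $N$ equally spaced points. So, modulo $2\pi$, the
$\theta_k$ are $N$ distinct points, with gaps between $\pi/N$ and $4\pi/N$.
A point outside $K$ lies on only two tangent lines, and so the $z_k$ are
distinct. Together with Equation \ref{meet}, this gives Property 1.

The $N$ lines bound a convex polygon $\Pi$ circumscribed about $K$. By
Equation \ref{meet} and the bound on the gaps, the side of $\Pi$ contained in
$\ell_k$ extends a distance at least $C/N$ in both directions from
$c(\theta_k)$. Here $C>0$ is a constant. On the other hand, Equations
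\ref{meet} and \ref{diff} give
$$|v_k-c(\theta_k)|=
\frac{|d(\theta_k,\theta_{k+1})+d(\theta_k,\theta_{k-1})|}{2}=O(1/N^2).$$
For large $N$, therefore, $v_k$ lies in the interior of that side. This is
Property 2. Property 3 also holds once $N$ is large.

Properties 1, 2 and 3 survive small changes in the lines. So, we can move the
lines slightly to make them defined over $\F$, without changing the direction
of any $\ell_{k_j}$.
\endproof

\subsection{Realizing a Sequence of Slips}

\begin{lemma}[Slip]
Let $G=S_r \circ \ldots \circ S_1$ be a composition of slips which are defined
over $\F$ and have distinct directions. Let $D \subset \R^2$ be bounded.
For every sufficiently large $n$ there is a convex $n$-gon $P$ within
$\epsilon$ of $K$, a homothety $h$ with positive factor, and an integer $N$,
with the following properties.

$P$ and $h$ are defined over $\F$, and $h(D)$ is disjoint from $P$.
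If $y \in D$ and $G(y)$ is defined, then the points $T^k(h(y))$ are defined and
lie outside $h(D)$ for $0<k<N$, and
\begin{equation}
T^N(h(y))=h(-G(y)).
\end{equation}
\end{lemma}

\startproof
Apply Lemma \ref{orbit} to the directions of the $S_j$. Write
$S_j=\tau'_j \circ \sigma_{u_j} \circ \tau_j$, choosing the orientation so that
for $k=k_j$ the vector $(-1)^k u_j$ points from $z_k$ toward $z_{k-1}$.
By Property 4, we can gather the translations and write
$$G=g_N \circ \ldots \circ g_1,$$
where $g_{k_j}=\sigma_{u_j}$ and each remaining $g_k$ is translation by some
vector $w_k$, possibly zero.

Let $\lambda>0$ be a small rational number. We let $P$ be the convex hull of the
following points.
\begin{itemize}
\item If $k$ is not one of the $k_j$, we take the point
$v_k+(-1)^k\lambda w_k/2$.
\item If $k=k_j$, we take the two points $v_k$ and
$v_k^+=v_k+(-1)^k\lambda u_j/2$.
\end{itemize}
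By Property 2, all $N+r$ of these points are vertices of $P$ when $\lambda$ is
small. In the second case, the segment $v_kv_k^+$ is a side of $P$ and is
contained in $\ell_k$.

Define $h_k(y)=z_k+(-1)^k\lambda y$ for $k=0,\ldots,N$. Let $D'$ be a disk
that contains $D$ and all the images $g_k \circ \ldots \circ g_1(D)$. We claim
that, for small $\lambda$,
\begin{equation}
\label{step}
T \circ h_{k-1}=h_k \circ g_k
\end{equation}
at all points of $D'$ where $g_k$ is defined.

The point $z=h_{k-1}(y)$ is close to $z_{k-1}$. By Properties 1 and 2, $T$
reflects $z$ in a vertex close to $v_k$. In the first case there is only one
such vertex, and since $2v_k-z_{k-1}=z_k$ we get
$$T(z)=2v_k+(-1)^k\lambda w_k-z_{k-1}-(-1)^{k-1}\lambda y=h_k(y+w_k).$$

Now suppose that $k=k_j$, and let $e=(-1)^ku_j$. The vector $e$ points against
the orientation of $\ell_k$, and $v_k^+$ is the end of the side $v_kv_k^+$
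that is nearer to $z$. If $z$ lies on the same side of $\ell_k$ as $P$, then
$T$ reflects $z$ in $v_k^+$. If $z$ lies on the other side, then $T$ reflects
$z$ in $v_k$. Since $P$ lies to the left of $e$, the former happens exactly when
$$0<\det\big(e,(-1)^{k-1}y\big)=-\det(u_j,y).$$
This says that $y$ lies to the right of the line of $\sigma_{u_j}$. We get
$T(z)=h_k(y+u_j)$ for such $y$, and $T(z)=h_k(y)$ for $y$ to the left of the
line. This proves Equation \ref{step}.

Set $h=h_0$. Since $N$ is odd, $h_N(y)=h(-y)$, and Equation \ref{step} gives the
formula for $T^N$. The points $z_k$ are distinct, and by Properties 1 and 2
they lie outside the convex hull of the $v_k$. So, for small $\lambda$, the sets
$h_k(D')$ with $0 \leq k<N$ are disjoint from each other and from $P$.

It remains to arrange that $P$ has $n$ sides when $n>N+r$. Before choosing
$\lambda$, take a very flat circular arc joining two adjacent vertices of the
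convex hull of the $v_k$. Add $n-N-r$ extra vertices with rational coordinates
very near the interior of this arc, in convex position. They lie strictly to the
right of every $\ell_k$, so they play no role in the argument.
\endproof

\section{Moving Polygons}

\subsection{Moving Points}

In this section we ignore the requirement of distinct directions. Suppose that
we have $M \geq 2$ points with distinct first coordinates. Using $M-1$ vertical
slips, one between each pair of neighbors, we can move the points vertically by
any amounts that are strictly increasing as a function of the first coordinate.
We call this a {\it vertical stage\/}. Likewise, if the points have distinct
second coordinates, a {\it horizontal stage\/} moves them horizontally by any
amounts that are strictly decreasing as a function of the second coordinate.
No point ever lies on the line of the slip being applied to it.

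\begin{lemma}
\label{nine}
Let $(x_i,y_i)$ and $(x'_i,y'_i)$ be two lists of $M$ points, each with
distinct first coordinates. There is a sequence of $9$ stages, alternately
vertical and horizontal, that takes $(x_i,y_i)$ to $(x'_i,y'_i)$ for all $i$.
\end{lemma}

\startproof
Let $L$ be large. We suppress the index $i$. The stages are as follows.
$$
\begin{array}{clll}
\mbox{stage} & \mbox{kind} & \mbox{new position} & \mbox{displacement} \\
1 & \mbox{vertical}   & (x,\ Lx)           & Lx-y \\
2 & \mbox{horizontal} & (-Lx,\ Lx)         & -(L+1)x \\
3 & \mbox{vertical}   & (-Lx,\ -Lx)        & -2Lx \\
4 & \mbox{horizontal} & (x',\ -Lx)         & Lx+x' \\
5 & \mbox{vertical}   & (x',\ L^2x')       & L^2x'+Lx \\
6 & \mbox{horizontal} & (-L^2x',\ L^2x')   & -(L^2+1)x' \\
7 & \mbox{vertical}   & (-L^2x',\ -L^2x')  & -2L^2x' \\
8 & \mbox{horizontal} & (x',\ -L^2x')      & (L^2+1)x' \\
9 & \mbox{vertical}   & (x',\ y')          & L^2x'+y'
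\end{array}
$$
In stages $1,4,5,9$, the first term of the displacement determines the order of
the displacements once $L$ is large. In each row, the displacement then has the
required monotonicity with respect to the coordinate that does not change.
\endproof

\subsection{Making the Directions Distinct}

\begin{lemma}
\label{stable}
Let $p_1,\ldots,p_M$ and $p'_1,\ldots,p'_M$ be two lists of points, each with
distinct first coordinates. There is some $\delta>0$ with the following
property. Let $\Omega$ be any finite set of directions, and let
$q_i,q'_i \in \F^2$ be within $\delta$ of $p_i,p'_i$ respectively.
Then there is a composition of slips which acts as translation by $q'_i-q_i$ on
the disk of radius $\delta$ about $q_i$, for each $i$. The slips are defined
over $\F$, and their directions are distinct and lie outside $\Omega$.
\end{lemma}

\startproof
Start with the slips from Lemma \ref{nine}. There is some $\delta_0>0$ such
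that, if we change the starting points and the data $(\ell,u,w)$ of the slips by
less than $\delta_0$, then each point stays on the same side of each line at the
moment when that slip is applied.

Take as unknowns the $2M-2$ lengths of the slips in stages $8$ and $9$, together
with the vector $w$ of the last slip. As long as the sides do not change, the
final positions of the $M$ points are an affine function
$$A: \R^{2M} \to \R^{2M}$$
of these unknowns. For the unperturbed slips, the linear part of $A$ is
invertible. Indeed, the lengths in stage $8$ control the $M-1$ successive
differences of the horizontal displacements, the lengths in stage $9$ do the
same for the vertical displacements, and $w$ moves all the points together.

Now replace $p_i$ by $q_i$. Perturb all the slips, as slightly as we like, so
that they are defined over $\Q$ and have distinct directions outside $\Omega$.
The new affine function is close to $A$. If $\delta$ is small enough, we can
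therefore solve for the unknowns so that the final positions are the $q'_i$, and
the solution is close to the original values. In particular the lengths stay
positive, and the sides do not change for any point within $\delta$ of $q_i$.
The adjusted slips are defined over $\F$, because they are obtained by solving
a linear system over $\F$ for multiples of rational vectors.
\endproof

\subsection{Arrangements}

Let $Q_1,\ldots,Q_M$ be polygons defined over $\F$. An {\it arrangement\/} of
them is a family of translates
$$Q_i+b_i+\Lambda p_i; \hskip 30 pt i=1,\ldots,M,$$
depending on a positive integer $\Lambda$. Here $b_i,p_i \in \F^2$ do not depend
on $\Lambda$, and the $p_i$ have distinct first coordinates. We call $p_i$ the
{\it site\/} of $Q_i$. The polygons in an arrangement are disjoint when
$\Lambda$ is large.

\begin{lemma}[Moving]
Given two arrangements of the same polygons, the following is true for all large
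$\Lambda$ and all finite sets $\Omega$ of directions. There is a composition of
slips that translates each polygon from its place in the first arrangement to
its place in the second. The slips are defined over $\F$, and their directions
are distinct and lie outside $\Omega$.
\end{lemma}

\startproof
For $M=1$, one slip whose line misses the polygon will do. Otherwise, shrink the
plane by a factor of $\Lambda$. This carries slips to slips. Apply Lemma
\ref{stable} with $q_i=p_i+b_i/\Lambda$, and with $q'_i$ defined likewise from
the second arrangement. For large $\Lambda$, the $i$th polygon lies in the disk
of radius $\delta$ about $q_i$.
\endproof

\section{Cutting and Gluing}

\subsection{Elementary Exchanges}

Let $Y$ be a union of finitely many pairwise disjoint polygons, which we call
{\it slots\/}. We say that a polygon exchange $E$ of $Y$ is
{\it elementary\/} if it is made of operations of the following three kinds.
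\begin{itemize}
\item {\bf Move:\/} One slot is mapped onto another by a point reflection.
\item {\bf Cut:\/} A line divides a slot into two polygons, and each of these is
mapped onto a slot by a point reflection.
\item {\bf Glue:\/} This is the inverse of a cut. Two slots are mapped, by point
reflections, onto the two polygons into which a line divides a third slot.
\end{itemize}
Each slot is a source for exactly one operation and a target for exactly one
operation. Translating the slots independently, while keeping them disjoint,
just conjugates $E$ to another elementary exchange.

\subsection{The Assembly Line}

\begin{lemma}
\label{line}
Let $f$ be a polygon exchange of a single polygon $X$, defined over $\F$.
There is an elementary exchange $E$, defined over $\F$ and having $X$ as a slot,
whose first return map to $X$ agrees with $f$ outside finitely many segments.
The return time is bounded.
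\end{lemma}

\startproof
Let $\cal L$ be the set of lines containing the sides of the $X_i$, and let
${\cal L}'$ be the set of lines containing the sides of the $f_i(X_i)$. Add to
both sets a rational line that meets the interior of $X$.

We divide $X$ into smaller and smaller polygons, always splitting one current
polygon in two along a line. First we split along the lines of $\cal L$, for as
long as possible. Each resulting polygon lies in some $X_i$, and we split it
further along the lines of $f_i^{-1}({\cal L}')$. The polygons that occur in
this process form a binary tree with root $X$. Its leaves are the cells into
which the lines of ${\cal L} \cup f_i^{-1}({\cal L}')$ divide the various $X_i$.

We build a second tree with root $X$ in the same way. This time we first use
${\cal L}'$, and then we use $f_i({\cal L})$ inside $f_i(X_i)$. Its leaves are
the cells into which the lines of ${\cal L}' \cup f_i({\cal L})$ divide the
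various $f_i(X_i)$. So, $f$ maps the leaves of the first tree bijectively onto
the leaves of the second.

The two roots share the slot $X$. For each other node $Q$ of either tree, let
$j$ be its depth, and make a new slot $\phi_Q(Q)$, where
$$\phi_Q(y)=(-1)^jy+{\rm constant}.$$
We choose rational constants so that the slots are disjoint, and we let $\phi_X$
be the identity. We define $E$ as follows.
\begin{itemize}
\item If $Q'$ is a child of $Q$ in the first tree, then $E$ maps $\phi_Q(Q')$
onto $\phi_{Q'}(Q')$ by $\phi_{Q'} \circ \phi_Q^{-1}$. These are the cuts.
\item If $Q'$ is a child of $Q$ in the second tree, then $E$ maps
$\phi_{Q'}(Q')$ onto $\phi_Q(Q')$ by $\phi_Q \circ \phi_{Q'}^{-1}$. These are
the glues.
\item Let $Q$ be a leaf of the first tree and let $Q'=f(Q)$. The map
$\phi_{Q'} \circ f \circ \phi_Q^{-1}$ takes one slot onto another. If it is a
point reflection, we use it as a move. If it is a translation, we add one more
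slot and write the translation as the composition of two moves.
\end{itemize}
$E$ is an elementary exchange. A point $y \in X$ that lies on none of the
dividing lines travels from the root to a leaf of the first tree, crosses to the
second tree, and travels back to the root. The maps $\phi_Q$ cancel along the
way, so the point arrives at $f(y)$.
\endproof

A single orbit of $f$ may have to be cut many times along parallel lines. The
point of Lemma \ref{line} is that $E$ makes these cuts in different slots. All
of them can therefore be made at the same moment, by a single side of the table.

\section{The End of the Proof}

\subsection{Elementary Exchanges as Compositions of Slips}

\begin{lemma}
\label{simulate}
Let $E$ be an elementary exchange defined over $\F$. After translating the slots
by suitable vectors of $\F^2$, there is a composition $G$ of slips such that
$G=-E$ wherever $E$ is defined. The slips are defined over $\F$ and have distinct
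directions.
\end{lemma}

\startproof
Let $\omega_1,\ldots,\omega_m$ be the distinct directions of the dividing lines
in the cuts and glues of $E$. Conjugating by a rotation with rational entries,
we may assume that none of them is vertical. We put the slots in an arrangement,
with sites $(1,0),(2,0),\ldots$, and we regard them as movable tiles. There will
be only finitely many arrangements in the proof, so one large $\Lambda$ works
for all of them. Whenever we use the Moving Lemma, we take $\Omega$ to consist
of $\omega_1,\ldots,\omega_m$ and all the directions used so far.

We treat the directions $\omega_1,\ldots,\omega_m$ one at a time. Let $\omega$ be
the current one, let $u \in \F^2$ be a nonzero vector with direction $\omega$,
and let $\ell$ be the line through the origin oriented by $u$. Number the cuts
and glues whose dividing line has direction $\omega$ by $i=1,2,\ldots$.
Each slot is a source for just one operation, so the tiles needed for these
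operations are still intact.

If the $i$th operation is a cut, let $Q_i$ be its source slot. If it is a glue,
let $Q_i$ be the negative of its target slot. Translate $Q_i$ so that its
dividing line is $\ell$, and let $Q_i^L$ and $Q_i^R$ be the parts to the left and
right of $\ell$. Since $E$ acts by point reflections, we have the following.
For a cut, $Q_i^L$ and $Q_i^R$ are translates of the negatives of the two target
slots. For a glue, they are translates of the two source slots.

Using the Moving Lemma, we bring the tiles to the following places.
\begin{itemize}
\item If the $i$th operation is a cut, its source tile goes to $Q_i+3i\Lambda u$.
\item If the $i$th operation is a glue, its two source tiles go to
$Q_i^L+3i\Lambda u$ and $Q_i^R+(3i-1)\Lambda u$.
\item Every other tile gets a site strictly to the left of $\ell$. We choose
these sites so that their first coordinates differ from each other and from
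those of the integer multiples of $u$.
\end{itemize}
Now we apply the slip $\sigma_{\Lambda u}$. This is the only time we use the
direction $\omega$. For a cut, the tile separates into the two tiles
$$Q_i^L+3i\Lambda u; \hskip 30 pt Q_i^R+(3i+1)\Lambda u.$$
For a glue, the two tiles come together and exactly fill $Q_i+3i\Lambda u$. From
now on we treat this polygon as one tile. The remaining tiles lie entirely to the
left of $\ell$ and do not move. The result is again an arrangement, so we can go
on to the next direction.

When all the directions have been treated, the tiles correspond bijectively to
the target slots, and the tile corresponding to a slot $Q$ is a translate of
$-Q$. (For the target of a move, this was true from the start.) The polygons $-Q$
themselves form an arrangement, with sites $(-1,0),(-2,0),\ldots$. One last use
of the Moving Lemma takes each tile onto the corresponding $-Q$.

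Let $G$ be the composition of all the slips we have used. If $Z$ is one of the
polygons on which $E$ is a point reflection, then $G$ acts on the interior of $Z$
as a translation taking $Z$ to $-E(Z)$. The map $-E$ does the same, and there is
only one such translation. Hence $G=-E$.
\endproof

\subsection{Proof of the Main Theorem}

We may assume that $X$ is a single polygon. Otherwise, enclose $X$ in a rational
rectangle and extend $f$ by the identity. The extension preserves $X$, so the
theorem for the extension implies the theorem for $f$.

Let $E$ be the elementary exchange from Lemma \ref{line}. Translate its slots as
in Lemma \ref{simulate}, and let $Y$ be their union. We get a composition $G$ of
slips, with distinct directions, such that $-G=E$. Now apply the Slip Lemma to
$G$, with $D=Y$. For every large $n$ it gives an $n$-gon $P$ within $\epsilon$ of
$K$, and a homothety $h$, such that $h(Y)$ is disjoint from $P$ and
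$$T^N \circ h=h \circ (-G)=h \circ E$$
wherever $E$ is defined. No point returns to $h(Y)$ before time $N$.

Thus the first return map of $T$ to $h(Y)$ is $h \circ E \circ h^{-1}$. One of
the slots is a translate of $X$, and we absorb this translation into $h$. By
Lemma \ref{line}, the first return map of $T$ to $h(X)$ is
$h \circ f \circ h^{-1}$, outside finitely many segments, and the return time is
bounded. Every step of the construction took place over $\F$. The Main Theorem
follows. $\spadesuit$

\section{References}

\noindent
[{\bf AF\/}] A. Avila and G. Forni, {\it Weak mixing for interval exchange
transformations and translation flows\/}, Ann. of Math. {\bf 165\/}:637--664
(2007).
\newline
\newline
[{\bf AGPR\/}] P. Ashwin, A. Goetz, P. Peres and A. Rodrigues, {\it Embeddings
of interval exchange transformations into planar piecewise isometries\/},
Ergodic Theory Dynam. Systems {\bf 40\/}:1153--1179 (2020).
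\newline
\newline
[{\bf BC\/}] N. Bedaride and J. Cassaigne, {\it Outer billiard outside regular
polygons\/}, J. London Math. Soc. {\bf 84\/}:303--324 (2011).
\newline
\newline
[{\bf BKRT\/}] A. Belyi, A. Kanel-Belov, P. Rukhovich and V. Timorin,
{\it Aperiodic points for outer billiards\/}, arXiv:2311.09643.
\newline
\newline
[{\bf G\/}] D. Genin, {\it Research announcement: boundedness of orbits for
trapezoidal outer billiards\/}, Electron. Res. Announc. Math. Sci.
{\bf 15\/}:71--78 (2008).
\newline
\newline
[{\bf GS\/}] E. Gutkin and N. Sim\'anyi, {\it Dual polygonal billiards and
necklace dynamics\/}, Comm. Math. Phys. {\bf 143\/}:431--449 (1992).
\newline
\newline
[{\bf Ke\/}] M. Keane, {\it Non-ergodic interval exchange transformations\/},
Israel J. Math. {\bf 26\/}:188--196 (1977).
\newline
\newline
[{\bf Ko\/}] R. Ko\l odziej, {\it The antibilliard outside a polygon\/},
Bull. Polish Acad. Sci. Math. {\bf 37\/}:163--168 (1989).
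\newline
\newline
[{\bf M\/}] J. Moser, {\it Is the solar system stable?\/}, Math. Intelligencer
{\bf 1\/}:65--71 (1978).
\newline
\newline
[{\bf N\/}] B. H. Neumann, {\it Sharing ham and eggs\/}, Iota, Manchester
University (1959).
\newline
\newline
[{\bf S1\/}] R. E. Schwartz, {\it Outer Billiards on Kites\/}, Annals of Math.
Studies {\bf 171\/}, Princeton University Press (2009).
\newline
\newline
[{\bf S2\/}] R. E. Schwartz, {\it Outer billiards, the arithmetic graph, and the
octagon\/}, arXiv:1006.2782.
\newline
\newline
[{\bf S3\/}] R. E. Schwartz, {\it Outer billiards on the Penrose kite:
compactification and renormalization\/}, arXiv:1102.4635.
\newline
\newline
[{\bf S4\/}] R. E. Schwartz, {\it Outer billiards, quarter turn compositions,
and polytope exchange transformations\/}, preprint (2016).
\newline
\newline
[{\bf S5\/}] R. E. Schwartz, {\it Survey lecture on billiards\/}, Proc. Int.
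Cong. Math. 2022, Vol. 4, 2392--2429.
\newline
\newline
[{\bf Ta\/}] S. Tabachnikov, {\it On the dual billiard problem\/}, Adv. Math.
{\bf 115\/}:221--249 (1995).
\newline
\newline
[{\bf Tu\/}] D. Turaev, {\it Polynomial approximations of symplectic dynamics
and richness of chaos in non-hyperbolic area-preserving maps\/}, Nonlinearity
{\bf 16\/}:123--135 (2003).
\newline
\newline
[{\bf VS\/}] F. Vivaldi and A. Shaidenko, {\it Global stability of a class of
discontinuous dual billiards\/}, Comm. Math. Phys. {\bf 110\/}:625--640 (1987).

\end{document}
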